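# Counting Knapsack Solutions in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The #Knapsack problem asks how many subsets of $n$ given items fit into a knapsack. It is #P-hard, and the time needed to approximate the answer within a factor $1\pm\varepsilon$ has been studied for over thirty years.

We give a deterministic algorithm that sorts the items and then runs in time $O(n)+\widetilde O(\varepsilon^{-18})$. We also give a randomized algorithm that runs in time $\widetilde O(n/\varepsilon^2)$. The latter improves the $\widetilde O(n^{3/2}/\varepsilon^2)$ bound of Feng and Jin (SODA 2025) for every $\varepsilon$. In both results the dependence on $n$ is optimal up to logarithmic factors.

Our approach parallels the method of Polak, Rohwedder, and Węgrzycki (ICALP 2021) for optimization, and adapts their bundling of items. We find a reference point in linear time, show that almost all solutions stay close to it, and convolve only the deviations.

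## 1 Introduction

An instance of #Knapsack consists of $n$ items with positive integer sizes $s_1,\dots,s_n$ and a capacity $t$. Writing $s(Y)=\sum_{i\in Y}s_i$, we call $Y\subseteq[n]$ a *solution* if $s(Y)\le t$. The task is to determine the number $Z$ of solutions. Since this is #P-hard, one asks for a *$(1\pm\varepsilon)$-approximation*, that is, a number between $(1-\varepsilon)Z$ and $(1+\varepsilon)Z$.

The problem is a standard test case for approximate counting. It has been attacked with Markov chains [18], with dynamic programming followed by sampling [5], and deterministically [10]. Feng and Jin [8] brought the randomized running time below $n^2$. This leaves a basic question: can solutions be counted approximately in about the time needed to read the input, and can it be done without randomness?

### 1.1 Our results

We answer both parts positively. We use the word RAM in which every input number fits in a word. The notation $\widetilde O(\cdot)$ hides polylogarithmic factors.

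**Theorem 1.1.** *Given the items sorted by size, a $(1\pm\varepsilon)$-approximation of $Z$ can be computed deterministically in time $O(n)+\varepsilon^{-18}\operatorname{polylog}(1/\varepsilon)$.*

Including the sorting, the time is near-linear for every $\varepsilon\ge n^{-1/18}$. On unsorted input $\Omega(n)$ time is necessary, because changing one item can double $Z$. Randomization gives a much better dependence on $\varepsilon$.

**Theorem 1.2.** *A $(1\pm\varepsilon)$-approximation of $Z$ can be computed with probability at least $2/3$ in time $\widetilde O(n/\varepsilon^2)$.*

Our approach parallels the algorithm of Polak, Rohwedder, and Węgrzycki [19] for the optimization problem. They compute a greedy solution in linear time, show by a proximity argument that an optimum lies near it, and run convolutions only in that neighborhood. For Subset Sum they also pack equal items into bundles.

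For counting, our reference point is a fractional solution, viewed as a product distribution. Our proximity lemma says that whatever is very unlikely under this distribution is also rare among the solutions. This confines the convolutions to short windows. The sizes are arbitrary, so at first there are no equal items to bundle. The main work is to show that most items can be treated as copies of a few sizes, at the price of a single Gaussian correction.

Our results have two limitations. We treat only the 0-1 problem. Moreover, the exponent $18$ is large, and for very small $\varepsilon$ the earlier deterministic schemes remain faster than Theorem 1.1.

### 1.2 Related work

**Randomized counting.** Dyer et al. [6] gave a subexponential algorithm, and Morris and Sinclair [18] gave the first polynomial one. Dyer [5] combined rounding with rejection sampling. Feng and Jin [8] accelerated his approach by splitting the items into size classes and using fast convolution. Size classes also appear in our Section 4.

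**Deterministic counting.** The first deterministic schemes are due to Gopalan, Klivans, Meka, Štefankovič, Vempala, and Vigoda [10]. They were developed further by Halman [11] and by Gawrychowski, Markin, and Weimann [9]. A recent preprint of Jin, Park, and Saha [15] announces a faster deterministic scheme. We were not able to consult its precise bound, so it is missing from Table 1. We know of no earlier scheme, even a randomized one, that is near-linear in $n$.

**Table 1.** Approximation schemes for #Knapsack.

| Running time | Deterministic | Reference |
|---|---|---|
| $\widetilde O(n^{5/2}+n^2\varepsilon^{-2})$ | no | Dyer [5] |
| $\widetilde O(n^3\varepsilon^{-1})$ | yes | Gopalan et al. [10] |
| $\widetilde O(n^{5/2}\varepsilon^{-3/2})$ | yes | Gawrychowski et al. [9] |
| $\widetilde O(n^{3/2}\varepsilon^{-2})$ | no | Feng and Jin [8] |
| $O(n\log n)+\widetilde O(\varepsilon^{-18})$ | yes | **Theorem 1.1** |
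| $\widetilde O(n\varepsilon^{-2})$ | no | **Theorem 1.2** |

**Proximity in optimization.** The proximity argument of [19] builds on Eisenbrand and Weismantel [7]. Refinements of it led to Knapsack algorithms that are near-quadratic in the largest size [3, 13]. See [14] for recent progress on Subset Sum.

**Limit theorems.** Our product distribution is the classical exponential tilt of large deviation theory [1]. Barvinok and Hartigan [2] used such distributions to derive Gaussian counting formulas under regularity assumptions. To handle arbitrary sizes we adapt the critical index argument from the study of halfspaces [4, 20]. We apply it to differences between nearby sizes.

## 2 Techniques

This section collects the tools for the two algorithms. We assume that $\varepsilon\le 1/2$, that $s_i\le t$ for all $i$, and that $n$ exceeds a suitable absolute constant.

### 2.1 Proximity for counting

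**Lemma 2.1.** *Given the sorted sizes, in $O(n)$ time we can compute $\lambda\in[1/t,\,n/t]$ such that*
$$B:=e^{\lambda t}\prod_{i\in[n]}\bigl(1+e^{-\lambda s_i}\bigr)\le 5n^6Z .$$

*Proof.* Let $\psi(y)=y/(1+e^y)$ and $F(\theta)=\theta-\sum_i\psi(\theta s_i/t)$. For $y\ge0$ we have $0\le\psi\le1/2$ and $|\psi'|\le1$. Hence $F(1)\le1$, $F(n)\ge n/2$, and $F$ is $(n+1)$-Lipschitz. Bisection finds $\theta\in[1,n]$ with $1\le F(\theta)\le2$ after $O(\log n)$ evaluations of $F$ with error at most $1/10$. We set $\lambda=\theta/t$.

To evaluate $F$ quickly, ignore the sizes below $t/n^3$, which contribute at most $1/n$. In one pass, cut the others into $O(n^{2/3}\log n)$ runs within which sizes differ by a factor of at most $1+n^{-2/3}$. Replace each size by the average of its run. The first-order errors cancel and $y^2\psi''(y)$ is bounded, so the total error is $O(n^{-1/3})$. Each evaluation now takes $\widetilde O(n^{2/3})$ time.

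Multiply all sizes and $t$ by $\lambda$, so that $1\le t\le n$. Let $X$ contain each item independently with probability
$$p_i=\frac1{1+e^{s_i}}\le\frac12 .$$
For every set $Y$,
$$\Pr[X=Y]=e^{\,t-s(Y)}/B. \tag{1}$$
The variable $s(X)$ has mean in $[t-2,t-1]$ and variance at most $\sum_i s_i^2e^{-s_i}\le n-1$. Markov's inequality gives $\Pr[s(X)\le t]\ge1/n$. Cantelli's inequality gives $\Pr[s(X)\ge t-3]\ge1/n$. The probability that $X$ contains an item larger than $3\ln n$ is at most $n^{-2}$.

Let $X'$ be an independent copy of $X$. With probability at least $1/(4n^2)$ we have $s(X)\le t$ and $s(X')\ge t-3$, and neither set contains an item larger than $3\ln n$. Turn $X$ into $X'$ one coordinate at a time. On this event, the last intermediate set of size at most $t$ has size at least $t-3\ln n$. Each of the $n+1$ intermediate sets is distributed as $X$, so
$$\Pr[\,t-3\ln n\le s(X)\le t\,]\ge\frac1{4n^2(n+1)} .$$
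By (1), each set in this event has probability at most $n^3/B$. Thus $B\le4n^5(n+1)Z\le5n^6Z$. ∎

From now on the instance is scaled as in this proof, and $X$ and $p_i$ keep their meaning. The *mass* of a set of items is the sum of their $p_i$. By (1), every family $\mathcal E$ of sets $Y$ with $s(Y)\le t+1$ satisfies
$$|\mathcal E|\le eB\Pr[X\in\mathcal E]\le n^7Z\,\Pr[X\in\mathcal E]. \tag{2}$$
This is the form of proximity that we use. It remains valid when a change of the instance increases $B/Z$ by a constant factor.

### 2.2 Approximate convolution

For a nonnegative measure $A$ on $\mathbb R$, let $A(y)$ be the weight of $(-\infty,y]$. The *counting measure* of a set of items has a unit atom at $s(Y)$ for each of its subsets $Y$. The counting measure of a disjoint union is the convolution of the counting measures of the parts. Since $(A*D)(y)=\int A(y-x)\,dD(x)$, inequalities of the form "$A'(y)\le cA(y)$ for all $y$" are preserved under convolution.

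The *spread* of a finitely supported measure is $1$ plus the logarithm of the ratio between its total weight and the weight of its leftmost atom.

**Lemma 2.2** (cf. [9, 10, 11]). *Let $0<\eta<1$.*

*(a) Given a measure $A$ with $a$ atoms and spread $W$, in time $\widetilde O(a)$ we can compute $A'$ with $O(W/\eta)$ atoms such that $(1-\eta)A(y)\le A'(y)\le A(y)$ for all $y$.*

*(b) Let $A$ be the convolution of $r$ given measures with $a$ atoms in total, restricted to $(-\infty,y_0]$, where $y_0\le\infty$. If $A$ has spread $W$, such an $A'$ can be computed in time $\widetilde O(arW/\eta)$.*

*Proof.* (a) Scan the atoms from the left and keep the first one. Afterwards, keep a position whenever the cumulative weight has grown by a factor of more than $1+\eta$ since the last kept position. Give it all the weight accumulated in between.

(b) Translate and scale each factor so that its leftmost atom has position $0$ and weight $1$, and adjust $y_0$ accordingly. Every partial convolution is then dominated by the full one. Convolve the factors one at a time. After each step, discard the atoms beyond $y_0$ and apply (a) with parameter $\eta/(2r)$. Every intermediate result has $O(rW/\eta)$ atoms. Finally, apply (a) with parameter $\eta/2$. ∎

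### 2.3 Tools from probability

We use three standard estimates.

- *Chernoff.* From a set of mass at most $M$, the set $X$ takes at least $6M$ items with probability at most $2^{-6M}$.
- *Bernstein.* Suppose a sum of independent centered variables, each bounded by $b$ in absolute value, has variance at most $\sigma^2$. If $1\le\Lambda\le\sigma/b$, its absolute value exceeds $\Lambda\sigma$ with probability at most $2e^{-\Lambda^2/3}$.
- *Berry–Esseen.* If such a sum has variance exactly $\sigma^2$, its distribution function differs from that of $\mathcal N(0,\sigma^2)$ by $O(b/\sigma)$.

We also need a smoothing inequality. Write $\widehat P(\beta)=\int e^{\mathrm i\beta x}dP(x)$.

**Lemma 2.3.** *Let $P$ and $G$ be finite measures, where $G$ has density at most $d$. For every bounded interval $I$ and every $\Theta>0$,*
$$|P(I)-G(I)|=O\Bigl(\bigl(|I|+\tfrac1\Theta\bigr)\int_{-\Theta}^{\Theta}|\widehat P-\widehat G|+\frac d\Theta\Bigr).$$

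*Proof.* Selberg constructed continuous integrable functions $f^-\le\mathbf 1_I\le f^+$ with $\|f^\pm-\mathbf 1_I\|_1=2\pi/\Theta$ whose Fourier transforms vanish outside $[-\Theta,\Theta]$; see [21]. These transforms are bounded by $|I|+2\pi/\Theta$. By Fourier inversion, the first term bounds $|\int f^\pm\,d(P-G)|$. The second term bounds $|\int f^\pm dG-G(I)|$. ∎

## 3 Deterministic counting

In this section we prove Theorem 1.1. If $n<\varepsilon^{-2}$, the algorithm of [10] is fast enough, so assume $n\ge\varepsilon^{-2}$. Let $\Lambda=\ln n$, and let $\delta$ be the largest power of two not exceeding $\varepsilon/\Lambda^{11}$. Then $\delta\ge1/n$. Set
$$K=\lceil\Lambda/\delta\rceil,\qquad L=\delta^{-4},\qquad J=\lceil\Lambda^2\rceil .$$
A quantity is *negligible* if it is $e^{-\omega(\Lambda)}$, uniformly over all instances.

> **Algorithm 1.**
> 1. Scale the instance (Lemma 2.1).
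> 2. Split the items into a sparse set and clusters (Lemma 3.1).
> 3. Compute a measure $A'$ for the sparse set (Lemma 3.2).
> 4. Compute a measure $D'$ for the clusters (Lemma 3.3).
> 5. Return $(A'*D')(t)$.

The sparse set may be large, but a typical solution uses few of its items. A cluster consists of many items of nearly equal size. With $v_i=p_i(1-p_i)$, define for each cluster $C_j$
$$V_j=\sum_{i\in C_j}v_i,\qquad \mu_j=\frac1{V_j}\sum_{i\in C_j}v_is_i,\qquad a_i=s_i-\mu_j\quad(i\in C_j),\qquad \tau_j^2=\sum_{i\in C_j}v_ia_i^2 .$$
Let $\tau^2=\sum_j\tau_j^2$. Note that $\sum_{i\in C_j}v_ia_i=0$.

**Lemma 3.1.** *In $O(n)$ time we can partition the items into a sparse set and at most $K$ clusters, and modify the sizes of clustered items, so that $Z$ changes by a factor $1\pm1/n$, $B$ changes by at most a constant factor, and:*

1. *the sparse set has mass at most $M:=2KL$;*
2. *every cluster has $V_j\ge L/4$ and $\mu_j\le2\Lambda$;*
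3. *every clustered item has $|a_i|\le h:=C\delta\min\{1,\tau\}$, for an absolute constant $C$.*

Property 3 allows $\tau=0$, in which case all $a_i$ vanish. The next two lemmas refer to the modified instance. Let $A$ and $D$ be the counting measures of the sparse and of the clustered items, so that $Z=(A*D)(t)$. Let $B_A$ and $B_D$ be the products of $1+e^{-s_i}$ over these two sets, so that $B=e^tB_AB_D$.

**Lemma 3.2.** *In time $O(n)+\widetilde O(\delta^{-18})$ we can compute a measure $A'$ such that $A'(y)\le A(y)$ for all $y$ and $(A'*D)(t)\ge(1-O(\delta))Z$.*

**Lemma 3.3.** *In time $O(n)+\widetilde O(\sqrt n\,\delta^{-11/2})$ we can compute a measure $D'$ such that, for all $y$,*
$$|D'(y)-D(y)|\le O(\delta\Lambda^{10})\,D(y)+n^{-8}B_De^y .$$

*Proof of Theorem 1.1.* By Lemma 3.2, $(A'*D)(t)=(1-O(\delta))Z$ and
$$\int e^{-y}\,dA'(y)=\int A'(y)e^{-y}\,dy\le\int A(y)e^{-y}\,dy=B_A .$$
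Integrating the bound of Lemma 3.3 against $A'$ therefore gives
$$|(A'*D')(t)-(A'*D)(t)|\le O(\delta\Lambda^{10})Z+n^{-8}B=O(\delta\Lambda^{10})Z .$$
The total relative error is $O(\varepsilon/\Lambda)$, which is at most $\varepsilon$.

Step 5 needs one binary search per atom of $A'$. The running time is thus $O(n)+(\sqrt n\,\varepsilon^{-11/2}+\varepsilon^{-18})\operatorname{polylog}n$. If $\varepsilon\ge n^{-1/20}$, this is $O(n)$. Otherwise $\sqrt n\le\varepsilon^{-10}$ and $\log n=O(\log(1/\varepsilon))$, which gives the stated bound. ∎

We prove the three lemmas using real arithmetic and discuss precision in Section 3.4.

### 3.1 Splitting the items

*Proof of Lemma 3.1.* A *cell* consists of the items with sizes in $[j\delta,(j+1)\delta)$, where $0\le j<K$. It is *heavy* if its mass is at least $L$. All items outside heavy cells go to the sparse set, and their mass is at most $KL+1$. If no cell is heavy, we are done. Note that within a cell the $p_i$ differ by a factor of at most $e^\delta\le1.1$.

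For an item $i$ of a heavy cell, let $b_i$ be the distance from $s_i$ to the median size of its cell. Order the items of all heavy cells by nonincreasing $b_i$. From the front of this order cut off groups $G_1,\dots,G_J$, each of mass between $\delta^{-2}$ and $2\delta^{-2}$. Their total mass is at most $L/\Lambda^2$, so they contain an $O(\Lambda^{-2})$ fraction of the items of each heavy cell. In particular, a heap on the two ends of the sorted cells extracts them in $O(n)$ time.

For $1\le g\le J+1$, let $h_g$ be the largest $b_i$ outside $G_1\cup\dots\cup G_{g-1}$. Give every grouped item $i$ its own partner $i'$, namely an ungrouped item of the same cell that lies at the median or on the opposite side of it. There are enough such items. Since $b_{i'}\le b_i$,
$$h_{g+1}\le|s_i-s_{i'}|\le2h_g\qquad\text{for } i\in G_g. \tag{3}$$

**Case 1: $0<h_g\le8h_{g+1}$ for some $g\le J$.** Move $G_1,\dots,G_{g-1}$ to the sparse set. The remainders of the heavy cells are the clusters, and no size changes. By (3),
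$$\tau^2\ge\sum_{i\in G_g}\min\{v_i,v_{i'}\}\frac{(a_i-a_{i'})^2}2=\Omega(\delta^{-2}h_{g+1}^2)>0 .$$
Every clustered item has $|a_i|\le2h_g\le16h_{g+1}=O(\delta\tau)$, and also $|a_i|\le\delta$. This is property 3.

**Case 2: $h_{g+1}\le h_g/8$ for all $g\le J$.** Move all groups to the sparse set. The remainders of the heavy cells are the clusters, and we change every size in them to the median of its cell. Then $\tau=0$.

The size of any set changes by at most $\xi=nh_{J+1}\le n8^{-J}\le1$. Hence $B$ changes by a factor of at most $e$. If $\xi=0$, nothing changes. Otherwise, by (2), it suffices to show that $\Pr[|s(X)-t|\le\xi]$ is negligible for the sizes before the change.

Reveal $X$ outside the pairs $\{i,i'\}$, and reveal how many items it takes from each pair. A pair contributes exactly one item with probability at least $p_i/2$. So every group has such a pair, except with probability at most $Je^{-\delta^{-2}/2}$. Choose one such pair for every even $g\le J/2$, and reveal all other pairs.

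What remains are $\lfloor J/4\rfloor$ independent binary choices, in which each outcome has probability at most $0.6$. Let $d_g$ be the size difference within the pair chosen from $G_g$. By (3), $d_{g+2}\le2h_{g+2}\le h_{g+1}/4\le d_g/4$. Different joint outcomes therefore give values of $s(X)$ that differ by at least
$$\tfrac23\min_g d_g\ge\tfrac23\,8^{J/2}h_{J+1}>2\xi .$$
At most one joint outcome has $|s(X)-t|\le\xi$. Its probability is at most $0.6^{\lfloor J/4\rfloor}$, which is negligible.

In both cases the sparse set has mass at most $KL+1+L/\Lambda^2\le M$. Each cluster keeps mass at least $L/2$, and $v_i\ge p_i/2$. Its sizes are below $K\delta\le2\Lambda$. This gives properties 1 and 2. ∎

### 3.2 Rounding the sparse items

We reduce the number of distinct sizes by geometric grouping, in the spirit of [16].

*Proof of Lemma 3.2.* Number the sparse items $1,\dots,n'$ by nondecreasing size. Let $k_0=6M$ and $q=k_0/\delta$. Cut the items into consecutive blocks, where the block starting at $i$ ends at $\min\{n',\,i+\lfloor i/q\rfloor\}$. There are $O(q\log n)$ blocks. Round each size up to the largest size in its block.

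Let $A''$ be the measure that counts, by rounded size, the subsets with at most $J$ items from each block and rounded size at most $y_0=9k_0\Lambda$. Clearly $A''(y)\le A(y)$ for all $y$.

Let $f(i)$ be the $i$-th positive integer not divisible by $q$. Then $f(i)\ge i+\lfloor i/q\rfloor$. So the rounded size of item $i$ is at most $s_{f(i)}$ whenever $f(i)\le n'$. Call a solution *good* if it contains

- (a) at most $k_0$ sparse items,
- (b) no item larger than $9\Lambda$,
- (c) at most $J$ sparse items with index in $f(I)$, for every block $I$, and
- (d) no sparse item whose index is divisible by $q$.

In a good solution, replace each sparse item $f(i)$ by the rounded item $i$. This map is injective, and its image is counted by $(A''*D)(t)$.

We show that all but $O(\delta)Z$ solutions are good. The set $X$ violates (a) with negligible probability and (b) with probability at most $n^{-8}$. The $p_i$ are nonincreasing, so $p_i\le M/i$. For a block $I$ starting at $i$, the mass of $f(I)$ is thus at most $(1+i/q)p_i\le1$. Hence $X$ violates (c) with negligible probability. By (2), only $O(Z/n)$ solutions violate (a), (b), or (c).

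For (d), let $z_i$ be the number of solutions that satisfy (a) and contain the sparse item $i$. Exchanging item $i+1$ for item $i$ shows that $z_i\ge z_{i+1}$. Therefore
$$\sum_{q\mid i}z_i\le\frac1q\sum_iz_i\le\frac{k_0Z}q=\delta Z .$$

It remains to approximate $A''$. Up to the restriction to $(-\infty,y_0]$, it is a convolution with one factor per block. Each factor has at most $J+1$ atoms, whose weights are binomial coefficients. The leftmost atom of $A''$ has weight $1$, and the total weight is at most $e^{y_0}B_A\le e^{y_0+2M}$. So the spread is $\widetilde O(k_0)$. Lemma 2.2(b) with $\eta=\delta$ yields $A'$ in time $\widetilde O(q^2k_0/\delta)$. Since $k_0=\widetilde O(\delta^{-5})$, this is $\widetilde O(\delta^{-18})$. ∎

### 3.3 A local limit theorem for the clusters

Let $x_i$ be the indicator of $i\in X$, and put
$$N_j=\sum_{i\in C_j}x_i,\qquad \nu_j=\mathbb EN_j,\qquad R_j=\sum_{i\in C_j}a_i(x_i-p_i),\qquad R=\sum_jR_j .$$
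The clustered items of $X$ have total size
$$S=c_0+\sum_j\mu_jN_j+R,\qquad\text{where } c_0=\sum_j\sum_{i\in C_j}p_ia_i. \tag{4}$$
The variable $S$ need not be close to a Gaussian at the precision we require. For example, it may be concentrated near a lattice. We show that the counts $N_j$ carry all such structure, and that $R$ may be replaced by an independent Gaussian.

Let $\varphi_V$ be the density of $\mathcal N(0,V)$. An integer $k$ is *typical* for $C_j$ if $|k-\nu_j|\le\Lambda\sqrt{V_j}$. We first treat one cluster, using the saddle point method.

**Lemma 3.4.** *Let $k$ be typical for $C_j$. Let $z=\alpha+\mathrm i\beta$ satisfy $|z|h\le\Lambda^{-5}$ and $|\alpha|\tau_j\le2\Lambda$. Define*
$$E_j(z)=\mathbb E\bigl[e^{zR_j}\mathbf 1\{N_j=k\}\bigr]\big/\varphi_{V_j}(k-\nu_j).$$

*(a) If $|\beta|\tau_j\le\Lambda^2$, then $E_j(z)=\exp\bigl(z^2\tau_j^2/2+O(\delta^2\Lambda^9+h|z|^3\tau_j^2)\bigr)$.*

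*(b) Otherwise, $|E_j(z)|\le e^{-\Omega(\Lambda^4)}$.*

*Proof.* Let $\chi_i(w)=\mathbb Ee^{w(x_i-p_i)}$. We use two estimates:
$$\chi_i(w)=\exp\bigl(v_iw^2/2+O(v_i|w|^3)\bigr)\qquad\text{for }|w|\le\tfrac12, \tag{5}$$
$$|\chi_i(a+\mathrm ib)|\le\exp\bigl(O(v_ia^2)-\Omega(v_ib^2)\bigr)\qquad\text{for }|a|\le\tfrac12,\ |b|\le4. \tag{6}$$
To verify them, let $p(w)=p_ie^w/(1-p_i+p_ie^w)$. The third derivative of $\ln\chi_i$ is $p(w)(1-p(w))(1-2p(w))=O(v_i)$, which gives (5). Estimate (6) follows from (5) and the identity
$$|\chi_i(a+\mathrm ib)|^2=\chi_i(a)^2\bigl(1-2p(a)(1-p(a))(1-\cos b)\bigr).$$

Write $V=V_j$, $\kappa=k-\nu_j$, and $\zeta=\kappa/V+\mathrm iu$. Recall that $V^{-1/2}\le2\delta^2$. Since $N_j-k$ is an integer,
$$\mathbb E\bigl[e^{zR_j}\mathbf 1\{N_j=k\}\bigr]=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-\zeta\kappa}\prod_{i\in C_j}\chi_i(\zeta+za_i)\,du .$$
When we sum the quadratic terms of (5) or (6) over $i\in C_j$, the mixed terms vanish, because $\sum_iv_ia_i=0$. So by (6) the integrand has modulus at most
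$$\exp\bigl(O(\Lambda^2)-\Omega(Vu^2+\beta^2\tau_j^2)\bigr).$$
As $\varphi_V(\kappa)\ge e^{-\Lambda^2}$, this proves (b).

For (a), the same bound shows that the range $|u|>\Lambda^3/\sqrt V$ contributes $e^{-\Omega(\Lambda^6)}$. This is a negligible fraction of $|\varphi_V(\kappa)e^{z^2\tau_j^2/2}|\ge e^{-O(\Lambda^4)}$. On the remaining range, (5) shows that the integrand equals
$$\exp\Bigl(-\frac{\kappa^2}{2V}-\frac{Vu^2}2+\frac{z^2\tau_j^2}2+O\bigl(V|\zeta|^3+h|z|^3\tau_j^2\bigr)\Bigr).$$
Here $V|\zeta|^3=O(\delta^2\Lambda^9)$ and $h|z|^3\tau_j^2=O(1/\Lambda)$. The error in the exponent is therefore a relative error of the same order. Integrating the positive function $e^{-Vu^2/2}$ gives (a). ∎

For a measure $P$, define
$$\Phi_P(y)=\int_{x\le y}e^{x-y}\,dP(x).$$
If $P$ is the law of $S$, then $D(y)=B_De^y\Phi_P(y)$. We write $F\approx F'$ if $|F-F'|$ is at most $O(\delta\Lambda^{10})F'$ plus a negligible quantity.

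If $\tau>0$, let $\ell=\min\{1,\tau\}/\Lambda$. Let $\Gamma_0$ have an atom of weight $\delta\ell\,\varphi_{\tau^2}(x)$ at every multiple $x$ of $\delta\ell$ with $|x|\le3\Lambda\tau$. If $\tau=0$, let $\Gamma_0$ be a unit atom at $0$.

**Lemma 3.5.** *Let $k_j$ be typical for every $j$, and let $P$ be the law of $R$ conditioned on $N_j=k_j$ for all $j$. Then*
$$\Pr[N_j=k_j\text{ for all }j]=\bigl(1\pm O(\delta\Lambda^{10})\bigr)\prod_j\varphi_{V_j}(k_j-\nu_j),$$
*and $\Phi_P(y)\approx\Phi_{\Gamma_0}(y)$ for all $y$.*

*Proof.* The clusters are independent and $K\delta^2\Lambda^9=O(\delta\Lambda^{10})$. So the first claim is Lemma 3.4(a) at $z=0$. The second claim is trivial if $\tau=0$, so assume $\tau>0$.

**The transform of $P$.** Let $\Psi(z)=\int e^{zx}dP(x)=\prod_jE_j(z)/E_j(0)$ and $\Theta=1/(2h\Lambda^5)$. Consider $z=\alpha+\mathrm i\beta$ with $|\alpha|\le2\Lambda/\tau$ and $|\beta|\le\Theta$. Since $h=O(\delta\tau)$, Lemma 3.4 applies to every cluster, and $\Lambda^2/\tau\le\Theta$. We claim that
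$$\Psi(z)=e^{z^2\tau^2/2}\bigl(1+O(\delta\Lambda^{10})\bigr)\quad\text{if }|\beta|\le\Lambda^2/\tau,\qquad |\Psi(z)|\le e^{-\Omega(\Lambda^4)}\quad\text{otherwise}. \tag{7}$$
In the first range all clusters are in case (a), and $h|z|^3\tau^2=O(\delta\Lambda^6)$. In the second range, each cluster in case (a) satisfies
$$|E_j(z)|\le\exp\bigl(\alpha^2\tau_j^2-\beta^2\tau_j^2/4+O(\delta^2\Lambda^9)\bigr).$$
If all clusters are in case (a), the product is at most $\exp(4\Lambda^2-\Lambda^4/4+1)$. Otherwise one factor is $e^{-\Omega(\Lambda^4)}$ and the others multiply to $e^{O(\Lambda^2)}$. This proves (7).

**One short interval.** Let $G=\mathcal N(0,\tau^2)$ and $I=(x_0-\ell,x_0]$, where $|x_0|\le2\Lambda\tau$. Put $\alpha=x_0/\tau^2$. Obtain $P_\alpha$ and $G_\alpha$ by multiplying $P$ and $G$ by the function $e^{\alpha x-\alpha^2\tau^2/2}$. Then $G_\alpha=\mathcal N(x_0,\tau^2)$. By (7), and because $\Theta\tau$ is polynomially bounded in $n$,
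$$\int_{-\Theta}^{\Theta}|\widehat{P_\alpha}-\widehat{G_\alpha}|=O(\delta\Lambda^{10}/\tau).$$
We also have $1/\Theta=O(\delta\Lambda^6\ell)$. For every interval $I'\subseteq I$, Lemma 2.3 now gives
$$|P_\alpha(I')-G_\alpha(I')|=O(\delta\Lambda^{10}\ell/\tau)=O(\delta\Lambda^{10})\,G_\alpha(I).$$
The function $e^{(1-\alpha)x}$ is monotone and varies on $I$ by at most a constant factor. Integrating over its level sets, we obtain
$$\int_Ie^x\,dP=\bigl(1\pm O(\delta\Lambda^{10})\bigr)\int_Ie^x\,dG=\bigl(1\pm O(\delta\Lambda^{10})\bigr)\int_Ie^x\,d\Gamma_0. \tag{8}$$
The last step compares an integral with a Riemann sum of step $\delta\ell$. Its relative error is $O(\delta)$, because the logarithm of $e^x\varphi_{\tau^2}(x)$ has slope $O(1/\ell)$ near $I$.

**Summing up.** Tile $(-\infty,y]$ by intervals of length $\ell$, starting from $y$. Apply (8) to the tiles with $|x_0|\le2\Lambda\tau$. All other tiles lie outside $[-\Lambda\tau,\Lambda\tau]$, where $\Gamma_0$ has negligible weight. So does $P$, by Markov's inequality and (7) at $z=\pm\Lambda/\tau$. Since $e^{x-y}\le1$ on all tiles, the claim follows. ∎

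### 3.4 Bundling

*Proof of Lemma 3.3.* Let $\Gamma_j$ have an atom of weight $\varphi_{V_j}(k-\nu_j)$ at $k\mu_j$ for every typical $k$. Let $\Gamma$ be the convolution of $\Gamma_0$ and all $\Gamma_j$, translated by $c_0$. By Bernstein's inequality, all $N_j$ are typical except with negligible probability. Conditioning on them in (4) and applying Lemma 3.5 gives
$$\frac{D(y)}{B_De^y}\approx\Phi_\Gamma(y).$$
So it suffices to approximate the measure $B_De^x\,d\Gamma(x)$.

Up to scaling and translation, this measure is a convolution of at most $K+1$ factors of the same form. Each has weight $\gamma(k)e^{k\mu}$ at position $k\mu$, where $\gamma$ is a Gaussian density of some variance $V$, and $k$ ranges over an interval of integers within $3\Lambda\sqrt V$ of its center. For $\Gamma_0$ with $\tau>0$ we have $\mu=\delta\ell$ and $V=(\tau/\mu)^2$.

A factor may have about $\sqrt n$ atoms, which is too many. As in [19], we split $k$ into a number of bundles and a remainder. Let the bundle size $2^b$ be the largest power of two not exceeding $\max\{1,\delta\sqrt V/(K\Lambda)\}$. Extend the range of $k$ to a whole number of bundles. This adds negligible weight to $\Gamma$. Next, replace $\gamma(k)$ by its value at the start of the bundle containing $k$. Since $\ln\gamma$ has slope $O(\Lambda/\sqrt V)$, each weight changes by a factor $1\pm O(\delta/K)$.

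The remainder can now be written in binary, as in [17]. The factor becomes the convolution of

- one measure with $O(K\Lambda^2/\delta)$ atoms, located at the starts of the bundles, and
- for each $c=0,\dots,b-1$, a measure with weight $1$ at $0$ and weight $e^{2^c\mu}$ at $2^c\mu$.

Altogether there are $r=\widetilde O(K)$ measures with $a=\widetilde O(K^2/\delta)$ atoms. Since $\sum_jV_j\le n$ and $\tau\le\sqrt n$, their convolution has spread
$$W=O\Bigl(K\Lambda^2+\Lambda\tau+\Lambda\sum_j\mu_j\sqrt{V_j}\Bigr)=\widetilde O(\sqrt{Kn}).$$
Lemma 2.2(b) with $\eta=\delta$ computes $D'$ in time $\widetilde O(arW/\delta)=\widetilde O(\sqrt n\,\delta^{-11/2})$. ∎

**Precision.** We store weights as floating-point numbers with $O(\log n)$ bits of mantissa and exponent, rounded down. The convolutions only add and multiply positive weights, so the accumulated relative error can be kept below $n^{-2}$.

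The values $p_i$ are needed only for $s_i\le2\Lambda$. Each is obtained with relative error $n^{-10}$ in constant time, from a table of $e^{-x}$ with step $n^{-1/2}$ and a Taylor polynomial of constant degree. The mass thresholds in Lemma 3.1 tolerate such errors. All cluster statistics, as well as $B_D$, are thus computed in $O(n)$ time.

Positions are stored in the original units. For the sparse items, and for the clusters in Case 2, they are exact integers. In Case 1 we compute $\mu_j$, $c_0$, and $\tau$ from the differences between the sizes and the medians of their cells. These differences are $O(h)$, so the results have error $O(hn^{-8})$. This needs only $O(\log n)$ fractional bits, since $h\ge n^{-O(1)}\lambda$. For fixed counts $k_j$, the errors translate $\Gamma_0$ by less than $\delta\ell$ and change the weights by a factor $1\pm O(\delta)$. Estimate (8) is unaffected by such changes.

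## 4 Randomized counting

In this section we prove Theorem 1.2. We now let $\Lambda=\ln(n/\varepsilon)$, $r=\lceil\Lambda^4\rceil$, and $\delta=\varepsilon/\Lambda^5$. Negligible still means $e^{-\omega(\Lambda)}$. A *class* consists of the items whose sizes are at most $9\Lambda$ and lie between two consecutive powers of $1+1/\Lambda$.

Fix a class. Let $D$ be its counting measure, $S$ the total size of its items in $X$, and $\sigma^2$ the variance of $S$. Its *window* is the interval $[\mathbb ES-\Lambda\sigma,\ \mathbb ES+\Lambda\sigma]$, with the ends rounded outward to multiples of $\lambda$.

**Lemma 4.1.** *For a class of mass at least $\Lambda^4$, in expected time $\widetilde O(n/\delta^2)$ we can compute a measure $D'$ that has the following properties with probability at least $1-1/(100r)$. It is supported in the window, it has spread $\widetilde O(\sqrt n)$, and $D'(y)=(1\pm O(\delta))D(y)$ for all $y$ in the window.*

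*Proof of Theorem 1.2.* Sort the items and apply Lemma 2.1. Delete all items larger than $9\Lambda$. By (2), this loses at most an $\varepsilon/n$ fraction of the solutions.

**Few classes.** If more than $r$ classes are nonempty, keep the $r$ classes with the largest sizes and set all other sizes to zero. Let $\xi$ be the sum of the sizes set to zero. We argue as in Case 2 of Lemma 3.1 that this is harmless.

Only $O(\Lambda\log\Lambda)$ classes contain sizes above $1$. So in the first $r/2$ nonempty classes we can find $\lceil\Lambda^2\rceil$ items of size at most $1$, each at least four times as large as the next. The smallest of them has size at least $4\xi$. Given the rest of $X$, at most one choice among these items yields $t<s(X)\le t+\xi$, and it has probability at most $(3/4)^{\Lambda^2}$. By (2), $Z$ changes by a negligible fraction. Also, $B$ changes by at most a constant factor. Each item of size zero contributes a factor $2$ to both $Z$ and $B$, and we set these items aside.

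**Light classes.** Merge the classes of mass below $\Lambda^4$. By (2), all but a negligible fraction of the solutions use at most $k_0=\lceil6r\Lambda^4\rceil$ of their items. Place these items at the leaves of a balanced binary tree. For each node and each $k\le k_0$, compute a measure for the $k$-element subsets below the node. To do so, convolve and add the measures of its children, and apply Lemma 2.2(a) with $\eta=\delta/(k_0\lceil\log_2n\rceil)$.

The measure for $k=0$ is exact. By induction, at height $d$ the measure for $k$ loses a factor of at most $(1-\eta)^{kd}$. All spreads are $O(k_0\log n)$, so each node takes time $\widetilde O(\delta^{-2})$. Adding the measures at the root, we count the subsets with at most $k_0$ items up to a factor $1-\delta$.

**Combining.** Apply Lemma 4.1 to each remaining class. By Bernstein's inequality and (2), all but a negligible fraction of the solutions lie in the window of every such class. For all $y$, the value $D'(y)$ is at most $(1+O(\delta))D(y)$. It is also at least $1-O(\delta)$ times the number of subsets of the class whose size is at most $y$ and lies in the window. Hence the convolution of all our measures, evaluated at $t$, is $(1\pm O(r\delta))Z$, where $r\delta=O(\varepsilon/\Lambda)$.

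We compress each of the at most $r+1$ measures to $\widetilde O(\sqrt n/\delta)$ atoms. Lemma 2.2(b) then evaluates the convolution in time $\widetilde O(n/\delta^2)$. Stopping after a constant multiple of the expected time gives the theorem. ∎

### 4.1 Sampling within a class

Sampling whole subsets could need about $\sqrt n/\delta^2$ samples, each of cost $n$. We sample several parts of the class separately and let the convolution form all combinations of these samples. The analysis is Hoeffding's variance calculation for U-statistics [12].

*Proof of Lemma 4.1.* Let the class have $n_c$ items, mass $\nu$, and largest size $s$. All its sizes are at least $\max\{s/2,\,s-9\}$. Hence $p_i=\Theta(e^{-s})=\Theta(\nu/n_c)$ and $\sigma=\Theta(s\sqrt\nu)$.

**Recentering.** For $\theta\ge0$, let $\Pr_\theta$ select item $i$ with probability $1/(1+e^{\theta s_i})$. We use the values $\theta=\max\{0,1-j/\sigma\}$ for integers $|j|\le2\Lambda$. Throughout this range $|\theta-1|s=o(1)$. So all item probabilities, and the variance of $S$, change only by factors $1+o(1)$.

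The derivative of $\mathbb E_\theta S$ with respect to $\theta$ is minus this variance. Thus we can cut the window into $O(\Lambda)$ intervals, called *zones*, and assign a value of $\theta$ to each. Every $y$ in a zone satisfies either $|y-\mathbb E_\theta S|\le\sigma$, or $\theta=0$ and $y\ge\mathbb E_0S$. Fix a zone and a point $y$ in it. Then
$$D(y)=\rho\,e^{\theta y}\prod_i(1+e^{-\theta s_i}),\qquad\text{where }\rho=\mathbb E_\theta f(S)\ \text{ and }\ f(x)=e^{\theta(x-y)}\mathbf 1\{x\le y\}. \tag{9}$$

**A lower bound on $\rho$.** Let $H=\min\{\sqrt\nu,\ 1+1/(\theta s)\}$. We claim that
$$\rho=\Omega\bigl(e^{-s}H/\sqrt\nu\bigr). \tag{10}$$
If $\theta=0$ and $y\ge\mathbb E_0S$, then $\rho\ge1/2$ by symmetry. Otherwise it suffices to show that $\Pr_\theta[x-s<S\le x]=\Omega(1/\sqrt\nu)$ whenever $|x-\mathbb E_\theta S|\le2\sigma$. Summing over the $\lfloor\sigma/s\rfloor$ such intervals directly below $y$ then gives (10).

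By Berry–Esseen, the interval $(x-C's,x]$ has probability $\Omega(1/\sqrt\nu)$ for a large enough constant $C'$. This remains true if we discard the sets with more than $1.2\nu$ items, which have probability $e^{-\Omega(\nu)}$.

Consider any family of sets with at most $1.3\nu\le0.65n_c$ items. Each member has $\Omega(n_c)$ one-item extensions, and each extension is $\Omega(\nu/n_c)$ times as likely as the member. Each extension arises from $O(\nu)$ members. So the extensions together have at least a constant fraction of the probability of the family.

Extending a set of size at most $x-s$ increases its size by at least $s/2$ and keeps it at most $x$. We repeatedly extend these sets and keep the others. After at most $2C'$ rounds all sizes lie in $(x-s,x]$, and we have lost only a constant factor. This proves (10).

**The estimator.** Split the class into $d=\lceil\Lambda\rceil$ parts of nearly equal cardinality. By Berry–Esseen, the sampled size $S'$ of one part falls into any given interval of length $s$ with probability $O(\sqrt{d/\nu})$. Together with $f\le1$, this gives for every $x$
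$$\mathbb E_\theta f(x+S')\le Q,\qquad\text{where } Q=O\bigl(\sqrt d\,H/\sqrt\nu\bigr)=O(\sqrt d\,e^s\rho).$$

Draw $N=\Theta(d^{3/2}e^s/\delta^2)$ independent samples from each part. Let $U$ be the average of $f$ over all $N^d$ sums of one sample per part. Then $\mathbb EU=\rho$.

Two of these sums share their samples on some set $T$ of parts. The expected product of their $f$-values is $\rho^2$ if $T$ is empty. It is at most $\rho$ if $T$ contains all parts, and at most $\rho Q$ otherwise. A given $T$ occurs for at most an $N^{-|T|}$ fraction of the pairs. Hence
$$\frac{\operatorname{Var}U}{\rho^2}\le\Bigl(\bigl(1+\tfrac1N\bigr)^d-1\Bigr)\frac Q\rho+\frac{N^{-d}}\rho\le\frac{\delta^2}{10}$$
for a suitable constant in $N$. Here we used that $\rho=\Omega(n^{-2})$ by (10), and that $N^{-d}$ is negligible. So $U=(1\pm\delta)\rho$ with probability at least $0.9$.

**Computing the estimator.** One sample from every part takes expected time $\widetilde O(\nu)$: jump between candidate items using geometric variables with the largest item probability, and accept each candidate with the appropriate ratio. All samples take time $\widetilde O(N\nu)=\widetilde O(n/\delta^2)$. Using $O(\Lambda)$-bit probabilities changes their joint law by less than $1/(1000r)$ in total variation.

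For each part, place weight $e^{\theta x}/N$ at each sampled size $x$. The convolution of these $d$ measures, evaluated at $y$, equals $e^{\theta y}U$. By (9), it provides an estimate of $D(y)$ for the whole zone at once.

Except with negligible probability, every sample is within $\Lambda\sigma$ of the mean of its part; otherwise we abort. All spreads are then $\widetilde O(\theta\sigma+1)=\widetilde O(\sqrt n)$. We compress each measure and convolve them using Lemma 2.2 with $\eta=\delta/d$. This takes time $\widetilde O(n/\delta^2)$.

**Accuracy on the whole window.** In each zone, take the pointwise median of $O(\Lambda)$ independent estimates. It is a nondecreasing step function. Since $1\le D\le2^n$ on the window, the multiples of $\lambda$ in a zone split into $O(n/\delta)$ intervals on which $D$ varies by a factor of at most $1+\delta$. By a union bound, with the required probability the medians are accurate at the ends of all these intervals. By monotonicity they are then accurate everywhere. Their running maximum over the window defines $D'$.

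Finally, we bound the spread. Let $B_c=\prod_i(1+e^{-s_i})$, taken over the class. We have $D(y)\le B_ce^y$. In the window, (9) and Jensen's inequality give
$$\frac{D(y)}{B_ce^y}=\rho\,\mathbb E_1e^{(1-\theta)(S-y)}\ge\rho\,e^{(1-\theta)(\mathbb E_1S-y)}\ge e^{-O(\Lambda^2)} .$$
So $D'$ has spread $O(\Lambda\sigma+\Lambda^2)=\widetilde O(\sqrt n)$. ∎
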